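# Deterministic and Exact Fully-dynamic Minimum Cut of Any Size in Polylogarithmic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that maintains an exact minimum cut of a fully-dynamic unweighted multigraph in polylogarithmic amortized update time, with no restriction on the size of the cut. The deterministic algorithm of El-Hayek, Henzinger, and Li (SODA 2026) takes $n^{o(1)}$ time and requires cut-size at most $2^{\Theta(\log^{3/4-c}n)}$. Its randomized extension by El-Hayek, Henzinger, Lolck, and Zheng (2026) takes $n^{o(1)}$ time for cut-size $n^{o(1)}$.

We have two main technical contributions. The first is a deterministic certificate, using no expander decomposition, that all small cuts are local. The second is a data structure that tracks the exact sizes of quadratically many near-minimum cuts.

## 1 Introduction

A minimum cut of an undirected graph is a smallest set of edges whose deletion disconnects it. We write $\lambda$ for its size. In a static graph it can be found in near-linear time, with randomization [Kar00] or without it [KT19, HLRW24].

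Under edge insertions and deletions, progress has come along two lines. The first restricts $\lambda$. Polylogarithmic update time is known for testing $\lambda\ge1$ and $\lambda\ge2$, either deterministic and amortized [HLT01] or randomized and worst-case [MPY26]. Thorup [Tho07] obtained $\tilde O(\sqrt n)$ time for polylogarithmic $\lambda$. Jin, Sun, and Thorup [JST24] obtained $n^{o(1)}$ worst-case time for $\lambda=(\log n)^{o(1)}$. El-Hayek, Henzinger, and Li [EHL26], building on [EHL25], reached $\lambda\le2^{\Theta(\log^{3/4-c}n)}$ in deterministic amortized $n^{o(1)}$ time. El-Hayek, Henzinger, Lolck, and Zheng [EHLZ26] then gave a randomized algorithm with amortized time $n^{o(1)}$ for $\lambda=n^{o(1)}$, and $n^{O(\sqrt\varepsilon)}$ for $\lambda\le n^\varepsilon$.

The second line allows every $\lambda$ and takes polynomial time [GHN+23, dVC25]. Most recently, Kenneth-Mordoch and Krauthgamer [KK26] obtained randomized $\tilde O(n^{12/13})$ time and deterministic amortized $\tilde O(n)$ time on simple graphs, and deterministic $\tilde O(n^{3/2})$ time on multigraphs.

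**Our main result.** We remove the restriction on $\lambda$ from the theorem of [EHL26] and make the update time polylogarithmic. The algorithm remains deterministic.

**Theorem 1.1 (Fully Dynamic Exact Mincut).** *Given $N\ge n$, a deterministic algorithm processes any $U\le N$ edge insertions and deletions in an initially empty unweighted multigraph on $n$ vertices in total time $(n+U)\log^{O(1)}N$. It outputs $\lambda$ after every update. On request, it lists the edges of a minimum cut in time $(1+\lambda)\log^{O(1)}N$.*

Testing $\lambda\ge1$ already needs $\Omega(\log n)$ amortized time [PD06], so the bound is optimal up to the exponent of the logarithm. That exponent is a large constant which we do not optimize. We do not obtain a worst-case bound.

As in [EHL26], it is enough to treat a narrow range of values.

**Problem 1.2 (Bounded Dynamic Minimum Cut).** We are given an integer $k$ divisible by 4 and a dynamic graph with $\lambda\ge k$ at all times. After each update:

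1. If $\lambda\le(1+1/6400)k$, output $\lambda$ and store a minimum cut implicitly.
2. Otherwise, report that $\lambda$ is larger.

**Theorem 1.3.** *There is $k_0=\log^{O(1)}N$ such that, for $k\ge k_0$, Problem 1.2 can be solved deterministically in total time $U\log^{O(1)}N$. Here $U$ counts initial edges and updates. The stored cut can be listed in time $k\log^{O(1)}N$.*

To deduce Theorem 1.1, detect $\lambda=0$ with [HLT01] and replace every edge by $k_0$ copies. Choose $O(\log N)$ values $k_0<k_1<\cdots$ whose ranges cover all possible nonzero values of $\lambda$, with one instance of Theorem 1.3 for each.

After an update that leaves the graph connected, visit the instances in increasing order until one outputs a value. Instance $s$ is then visited only when $\lambda\ge k_s$. On its first visit we initialize it. On later visits we give it the missing edges first and delete its obsolete edges afterwards, so its promise holds throughout. Each instance receives $O(k_0U)$ updates.

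**Organization.** Section 2 fixes notation and Section 3 gives an overview. Section 4 presents a tree packing data structure, which Section 5 uses to certify that small cuts are local. Section 6 describes the cluster hierarchy and Section 7 the summaries of its clusters. Section 8 maintains exact cut-sizes. Section 9 proves Theorem 1.3.

## 2 Preliminaries

**Definitions and Notations.** We write $\partial X$ for the number of edges leaving a vertex set $X$, and $w(X,Y)$ for the number of edges between disjoint sets. A *cut of a component* $C$ is the set of edges between two nonempty *sides* $X$ and $C\setminus X$. The component is *$c$-connected* if each of its cuts has at least $c$ edges. A set *crosses* $C$ if it contains some but not all of $C$. An edge consists of two *half-edges*, one at each end.

The notation $\tilde O$ hides powers of $\log N$. All graph sizes and identifiers are $N^{O(1)}$.

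We use dynamic spanning forests [HLT01, ST83]. They support the following deterministically, in $\tilde O(1)$ amortized time: edge updates, connectivity tests, total weights of components under changing vertex weights, reporting the next vertex of positive weight in a component, and finding the middle of a forest path. In particular, if a forest path has exactly one end in $X$, binary search finds an edge of the path leaving $X$ with $\tilde O(1)$ membership tests.

**Choice of parameter values.** Set $\theta=k/64$ and $\sigma=\theta/100$, so the range of Problem 1.2 is $[k,k+\sigma]$. Let
$$L=\lceil\log_2n\rceil,\qquad \Lambda=L+1,\qquad \psi=100\Lambda^2,\qquad q=400\psi k.$$
Theorem 5.1 supplies a number $q_0=\tilde O(k)$. We then set
$$\bar q=q_0+64q,\quad \beta=64+\lceil L\bar q/k\rceil,\quad \xi=\frac{\sigma}{\beta^2},\quad \delta=\frac{\sigma}{1000\Lambda},\quad \gamma=\frac{\delta}{10\beta^2}.$$
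Thus $\beta=\tilde O(1)$, and $\xi,\delta,\gamma$ are all $k/\tilde O(1)$. We choose $k_0$ so that every threshold of this form is at least 1.

## 3 Technical Overview

### 3.1 Overview of [EHL26]

That algorithm refines an expander decomposition along boundary-sparse cuts [HLRW24], contracts the pieces, and recurses. Cuts of small volume are listed with the help of a tree packing. Exactness comes from making the error of each contraction smaller than one edge, which costs a factor $\mathrm{poly}(\lambda)$. The recourse also multiplies from level to level.

### 3.2 Our techniques

**A hierarchy with additive recourse.** We assign levels to edges and push the smaller side of a sparse cut down, as in [HLT01]. A single potential pays for all levels. The goal is that every small cut of a cluster has a side with few high-level edges. This is unbreakability in the sense of [CCH+16], and it resembles the hierarchy of [PT07].

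**Certifying unbreakability.** A tree packing certifies connectivity, but here low-degree vertices are themselves small cuts and hide the others. We spread each vertex over many targets by a truncated random walk [ST13] and keep a hashed fraction of the targets. This raises degrees by far more than it raises any fixed cut, on average over polylogarithmically many seeds. We try all seeds.

**Exactness.** For each cluster with small boundary, we group its small cuts into polylogarithmically many classes. Cuts in one class nearly agree on the boundary, but we keep all of them. A near-minimum cut has at most two independent degrees of freedom, and two degrees of freedom form a Monge matrix, as in [MN20]. Under a unit update, the row minima of this matrix change according to one exchange in a scheduling matroid. Such matroids are treated in [GT84], and dynamically in [BGHK07].

## 4 A deterministic Tree Packing data structure

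The dynamic greedy packing of [TK00] takes time polynomial in the connectivity. We use exchange steps, as in matroid partitioning, to avoid this dependence.

**Theorem 4.1.** *Let $\tau$ be a positive integer and $\Gamma$ a dynamic graph. For a suitable $H=\Theta(\log N)$ divisible by 16, there is a deterministic data structure whose calls do one of the following:*

1. *Return a cut of a component with at most $\tau$ edges, and a membership test for its sides.*
2. *Provide $K=\tau H/16$ spanning trees of every component, with each edge in at most $H$ of them. Every component is then $\tau/16$-connected.*

*The total time is $\tilde O(u+\tau s)$. Here $u$ counts edge updates and calls. The number $s$ counts vertices, returned cuts, and the splits and merges of components from one call to the next.*

*Proof.* Add a root, joined to one vertex of each component by $\tau+1$ parallel edges. Repairing these edges at each call takes $O(\tau s)$ updates overall. A cut with at most $\tau$ edges avoids them, so its edges in any component that it meets form a cut of that component. We may therefore assume that $\Gamma$ is connected at each call.

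We keep $K$ spanning trees. A deleted edge remains in its trees as a *ghost*, and a new vertex is attached to each tree by a ghost. The *height* of a real edge is the number of trees containing it, and will be at most $H$. Ghosts have height $H+1$.

Let $I_j$ count the pairs of a tree and one of its edges of height at least $j$. Let $\Gamma_j$ consist of the real edges of height less than $j$. We maintain the components of each $\Gamma_j$, weighted by their real half-edges of height at least $j$. For each tree we maintain its edges sorted by height.

While a ghost remains, we have $1\le I_{H+1}\le\dots\le I_{H/2}<2^{H/2}$. So some $j\in[H/2,H]$ has $I_j\le2I_{j+1}$. Let $\Gamma_j$ have $r+1$ components. If $r\ge1$ and one of them has weight at most $\tau$, return its boundary.

Otherwise, either $r=0$ or
$$I_{j+1}\ge\frac12\cdot\frac H2\cdot\frac{\tau(r+1)}2\ge2Kr.$$
Thus the tree $T$ with the most edges of height above $j$ has $h\ge\max(1,2r)$ of them. Process these edges in turn. If the ends of $e$ are disconnected in $\Gamma_j$, add $e$ to it temporarily; this happens at most $r$ times. If they are connected, find on the forest path between them an edge $e'$ that reconnects $T-e$, and exchange $e$ for $e'$. Temporary edges stay in $T$, so $e'$ has height below $j$. Afterwards remove the temporary edges and update the heights.

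This takes $\tilde O(h)$ time and makes at least $h/2$ exchanges. Give each real edge its squared height as potential, and each occurrence of a ghost potential $2H+1$. Every exchange lowers the total. An edge update raises it by $\tilde O(1)$, and a new vertex by $\tilde O(\tau)$. ∎

## 5 Certifying that Small Cuts are Local

In this section $Q$ is a dynamic graph whose nodes may also carry dangling half-edges. The volume $\mathrm{vol}(x)$ counts all half-edges at $x$.

**Theorem 5.1.** *Suppose that at each call every node has volume at least $k$ and every component is $\theta$-connected. There are $q_0=\tilde O(k)$ and a deterministic data structure whose calls do one of the following:*

1. *Return a cut $F$ of a component, with the side of each endpoint, whose sides both have volume at least $\psi|F|$.*
2. *Certify that every cut of a component with at most $66q$ edges has a side of volume at most $q_0$.*

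*The total time is $\tilde O(u+ks)$. Here $u$ counts half-edge updates and calls, and $s$ counts nodes created, cuts returned, and splits and merges of components.*

The following parameters are local to this section. With large constants $c_1,c_2$, let $t=\lceil c_1\psi^2\log N\rceil$ and $f=\lceil c_2tq\log N\rceil$. Let $R=\tilde O(1)$ be a prime with $R\ge100\psi f/k$, and set
$$D=Rk,\quad \varepsilon=\frac1{4DR^4t},\quad b=\frac{k}{2R^4t},\quad g=\frac{\varepsilon kb}{200t},\quad M=\Big\lceil\frac2{\varepsilon k}\Big\rceil,\quad q_0=\frac3\varepsilon.$$

Each node is labeled *big*, with volume at least $D$, or *small*, with volume at most $2D$. When a label becomes invalid, we delete the node and its half-edges and reinsert them under a new identifier and the other label. The gap between $D$ and $2D$ pays for this.

### 5.1 Spreading a node

In one step of the lazy walk, half the mass of a node stays put. The other half is divided equally among its half-edges. Mass sent along a dangling half-edge stays put as well.

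**Algorithm 5.2 (Spreading a small node $x$).** If the component of $x$ has volume at most $2/\varepsilon$, then $x$ is *idle* and *watches* every node of it. Otherwise put mass 1 on $x$, and repeat the following while mass remains.

1. The nodes with mass are *active*, and $x$ watches them. Sort them by decreasing ratio of mass to volume. If a prefix $X$ has $\partial X\le\mathrm{vol}(X)/\psi$, return its boundary.
2. Make one step of the lazy walk. Mass that crosses an edge of multiplicity less than $b$ becomes a *token*, one for each edge and direction. Other mass entering a big node also becomes a token.
3. At each node $z$ with positive mass below $\varepsilon\,\mathrm{vol}(z)$, turn this mass into a token.

Tokens do not move, and the *target* of a token is the node where it lies. A token of the first kind *dies* when its edge is deleted. Once a watched node has undergone $g$ half-edge updates, we discard the result for $x$ and spread $x$ again at the next call.

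**Lemma 5.3.**

1. *The loop ends within $t$ steps and takes $\tilde O(k)$ time. A cut that it returns satisfies Theorem 5.1(1).*
2. *Every token has mass at least $\varepsilon/2$. The tokens of $x$ with a given small target have total mass at most $R^{-4}$. Its dead tokens have total mass at most $1/(4R)$.*
3. *Let $m_x(S)$ be the mass of the live tokens of $x$ whose targets are separated from $x$ by a node set $S$. Then $\sum_x\mathrm{vol}(x)\,m_x(S)\le10t\,\partial S$.*
4. *Each node is watched by $\tilde O(1)$ nodes.*

*Proof.* (1) The active nodes have total volume at most $1/\varepsilon$. So a returned prefix is the side of smaller volume, and a step takes $\tilde O(k)$ time. The masses are rationals with $\tilde O(1)$ bits.

Let $h$ be the ratio of mass to volume, and let $\|h\|^2=\sum_y\mathrm{vol}(y)h(y)^2$. If no prefix is returned, the sweep form of Cheeger's inequality [Chu97] gives
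$$\sum_{yz\in E(Q)}(h(y)-h(z))^2\ge\frac{\|h\|^2}{2\psi^2}.$$
The lazy walk has spectrum in $[0,1]$, so a step multiplies $\|h\|^2$ by at most $1-1/(4\psi^2)$. Removing mass only lowers it further. Initially $\|h\|^2\le1$, and an active node contributes at least $\varepsilon^2$.

(2) An active node sends between $\varepsilon/2$ and $1/k$ along each half-edge. In one step a small node receives tokens of mass at most $b/k+2D\varepsilon=1/(R^4t)$. The dead tokens of one step have mass at most $g/k$.

(3) Apart from its last move, a token travels only between pairs of multiplicity at least $b$. Each active node has had fewer than $g$ updates. So every transition used by a live token had probability at most $1+1/t$ times its probability in the current graph. The mass following any route is thus at most 10 times the probability of that route under the current lazy walk. Started from the stationary measure $\mathrm{vol}$, this walk carries mass $\partial S$ across the cut in each step.

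(4) Suppose $y$ is active for $x$ at some step. By the same comparison and reversibility, the current walk from $y$ is at $x$ after that many steps with probability $\Omega(\varepsilon k)$. This holds for $O(t/(\varepsilon k))$ nodes $x$.

The set watched by an idle node has had fewer than $\theta$ updates in total. At a call it is therefore a union of components, of volume at most $3/\varepsilon$. So $y$ also has $\tilde O(1)$ idle watchers. ∎

The last argument also shows that a component of volume above $q_0$ contains no idle node.

### 5.2 The hub graphs

We use $\tilde O(1)$ *seeds*, each of which *selects* some nodes. A seed consists of one of the first $\Theta(R^4\log N)$ primes $p$ and an affine form over $\mathbb F_R$. A node is selected if the form vanishes on the base-$R$ digits of its identifier modulo $p$. Two identifiers collide for at most an $R^{-4}$ fraction of the primes. So, for a uniform seed and $y\ne z$,
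$$\Pr[y\text{ is selected}]=1/R,\qquad \Pr[y\text{ and }z\text{ are selected}]\le R^{-2}+R^{-5}.$$

Fix a seed. Let $\omega(z)=1$ if $z$ is big, $\omega(z)=R$ if $z$ is small and selected, and $\omega(z)=0$ otherwise. The *weight* of a token is its mass times the $\omega$-value of its target. A small node *fails* if its tokens have total weight below $1/2$ when they are created. In particular, idle nodes fail. For any other small node, the total weight has mean 1 and variance at most $2R^{-3}$, so it fails with probability at most $8R^{-3}$.

A small node is *special* if it is selected or fails, and *ordinary* otherwise. The *hubs* are the big and the special nodes. An edge is *boosted* if it has a special end. The *hub graph* of the seed has the hubs as its vertices, and is built as follows.

1. Make $MR$ copies of each boosted edge, and $M$ copies of each other edge.
2. Give each ordinary node $x$ a set of $n_x$ *slots*. Here $n_x$ is a power of two between $d_x$ and $4d_x$, where $d_x=M\,\mathrm{vol}(x)+MR\cdot\#\{\text{boosted edges at }x\}$.
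3. Attach each edge copy at $x$ to its own slot, and join the slots of $x$ by a hypercube.
4. Assign each slot of $x$ to a live token of $x$, and identify the slot with the target of that token. A token of weight $a$ receives at most $\lceil4an_x\rceil$ slots.

The live tokens have weight at least $1/4$, so the assignment exists. It uses only tokens of positive weight, whose targets are hubs. By Lemma 5.3(2) and the choice of $M$, we have $\lceil4an_x\rceil\le8an_x$. The components of the hub graph correspond to those of $Q$.

For every seed we run Theorem 4.1 on the hub graph with $\tau=Mf$.

### 5.3 Correctness

**Lemma 5.4.** *A cut returned by one of these instances yields, in $\tilde O(k)$ time, a cut satisfying Theorem 5.1(1).*

*Proof.* Let $Y$ be a side of the returned cut. Let $X$ consist of the hubs in $Y$ and the ordinary nodes with at least half of their slots in $Y$. Call a slot *deviant* if it lies on the side opposite to its node.

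In a hypercube, a set with at most half of the vertices has at least as many outgoing edges as vertices. So if $c_x$ edges of the hypercube of $x$ are cut, then $x$ has at most $c_x$ deviant slots. Every copy of an edge leaving $X$ is cut or occupies a deviant slot. Hence there are at most $Mf$ such copies, and $\partial X\le f$.

Both sides contain a hub, so $\partial X\ge\theta$. Since $R\theta>f$, some edge leaving $X$ is not boosted. Each of its ends is big or ordinary. An ordinary end has half of its slots on its own side, and a small hub takes at most an $8R^{-3}$ fraction of its slots. So each side contains a big node or at least $R$ hubs. Its volume is at least $Rk\ge\psi f$.

To find the side of $x$, inspect $\min(n_x,2c_x+1)$ of its slots. Its deviant slots are found by searching from its cut hypercube edges. This lists all edges leaving $X$ in time $\tilde O(Mf)$. ∎

**Lemma 5.5.** *If no instance returns a cut, then Theorem 5.1(2) holds.*

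*Proof.* Suppose that a cut with side $S$ has $\partial S\le66q$, and that both sides have volume above $q_0$. Its component has no idle node. Call a slot of $x$ *wrong* if $S$ separates its target from $x$. We average over the seeds.

The expected number of copies of edges leaving $S$ is $O(M\,\partial S)$. Let $m_{xz}$ be the live mass of $x$ with target $z$. The number of wrong slots is at most
$$32M\sum_x\ \sum_{z\text{ separated from }x}m_{xz}\,\omega(z)\Big(\mathrm{vol}(x)+R\sum_yw(x,y)\,[y\text{ is special}]\Big).$$
We have $\mathbb E[\omega(z)]=1$. Also $\mathbb E\big[R\,\omega(z)[y\text{ is special}]\big]\le3$, unless $y=z$ is small. In that case the expectation is $R$, and the term contributes $Rm_{xz}w(x,z)\le w(x,z)$. These last terms count edges leaving $S$. By Lemma 5.3(3), the expected number of wrong slots is $O(Mt\,\partial S)$.

An edge of the hub graph leaves $S$ only if it is a copy of an edge leaving $S$ or is incident to a wrong slot. Each slot has $O(\log N)$ edges. If $c_2$ is large enough, some seed therefore has fewer than $Mf/16$ wrong slots and fewer than $Mf/16$ edges leaving $S$.

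For this seed both sides contain a hub, since a side without hubs would have more than $Mq_0$ wrong slots. This contradicts Theorem 4.1(2). ∎

### 5.4 Running time analysis

By Lemma 5.3(4), Algorithm 5.2 is run $\tilde O(u/g+s)$ times. A run changes only the tokens of $x$, its status, and the multiplicities of its $\tilde O(k)$ edges. An edge deletion kills $\tilde O(1)$ tokens, each with $\tilde O(1)$ slots, and we reassign these slots. Resizing slot sets by doubling and halving is charged to the changes of $d_x$. Components of a hub graph split or merge only when those of $Q$ do or when the set of hubs changes. Theorem 4.1 now gives the time bound, which proves Theorem 5.1.

## 6 The Cluster Hierarchy

We return to the $k$-connected graph $G=(V,E)$. Each edge has a *level* in $\{1,\dots,L\}$, and new edges have level $L$. Let $G_i$ consist of the edges of level at most $i$. Its components are the *$i$-clusters*. We keep the invariant that an $i$-cluster has at most $2^i$ vertices.

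An *$i$-port* is a half-edge of level greater than $i$. The *ports* of an $i$-cluster are its $i$-ports. Let $p_i(X)$ count the $i$-ports at $X$, and let $\partial_iX$ count the edges of $G_i$ leaving $X$. For $\varnothing\ne X\ne V$,
$$k\le\partial X\le\partial_iX+p_i(X).\tag{1}$$
In particular, every cluster other than $V$ has at least $k$ ports.

**Definition 6.1.** A cut $F$ of an $i$-cluster is *weak* if $|F|\le k/4$. It is *sparse* if $|F|\ge\theta$ and both sides have $p_{i-1}\ge\psi|F|$. Level $i$ is *unbreakable* if every cut of an $i$-cluster with at most $k+\sigma$ edges has a side with $p_{i-1}\le q$.

**Algorithm 6.2 (Processing a cut $F$ of an $i$-cluster).** A weak cut is processed by raising its edges to level $i+1$. For a sparse cut, let $A$ be a side with at most half of the vertices.

1. If $p_i(A)\ge15\Lambda^2|F|$, raise $F$ to level $i+1$.
2. Otherwise raise $F$ to level $i$, and lower all level-$i$ edges inside $A$ to level $i-1$.

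Raising to level $i+1$ happens only for $i<L$. The size invariant is preserved because $|A|\le2^{i-1}$.

Let $Q_i$ have the $(i-1)$-clusters as nodes and the level-$i$ edges between them as edges. All other $(i-1)$-ports are dangling, so volume in $Q_i$ equals $p_{i-1}$.

**Lemma 6.3.** *However the cuts are chosen, there are $\tilde O(U)$ level changes and $\tilde O(U)$ half-edge updates to the graphs $Q_i$. The number of processed cuts, and of splits and merges of clusters, is $\tilde O(U/k)$.*

*Proof.* Let $c_j$ be the number of $j$-clusters, and let $C_j(h)$ be the $j$-cluster containing the half-edge $h$. Define
$$\Phi=\sum_{j=0}^{L-1}\Big(4\Lambda k\,(n-c_j)+\sum_{j\text{-ports }h}\big(6\Lambda+\log_2(2|C_j(h)|)\big)\Big).$$
A port contributes between $6\Lambda$ and $7\Lambda$. An inserted edge adds at most $14\Lambda^2$, and a deletion adds nothing.

Consider a weak cut. At each level $j$ where it contains edges of $G_j$, it creates at most $k/2$ ports and at least one cluster. So $\Phi$ drops by at least $k/2$.

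For a sparse cut, raising $F$ adds at most $14\Lambda^2|F|$. In Case 1, the cluster of each $i$-port of $A$ is at least halved. So $\Phi$ drops by at least $|F|$.

In Case 2, let $a$ edges be lowered, and let $r\le16\Lambda^2|F|$ be the number of $(i-1)$-ports that remain in $A$. Since $2a+r\ge\psi|F|$, we have $a\ge42\Lambda^2|F|$. In particular $|A|\ge2$, so $i\ge2$. By (1), there are at most $(2a+r)/k$ merges. So $\Phi$ changes by at most
$$14\Lambda^2|F|-12\Lambda a+\Lambda r+4\Lambda(2a+r)\le94\Lambda^3|F|-4\Lambda a\le-\Lambda a.$$
This bounds the level changes, the processed cuts, and the merges. There are no more splits than merges, because all clusters below level $L$ start as singletons.

When a cluster splits, we move the ports of the part with fewer vertices to a new node of $Q_i$. The logarithmic term of each moved port drops by at least 1, and these terms increase by $\tilde O(U)$ in total. After the merges of Case 2, we move the $r$ remaining ports once. ∎

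We run Theorem 4.1 on every $G_i$ with $\tau=k/4$. A state is *clean* if none of these instances returns a cut. In a clean state every cluster is $\theta$-connected. Moreover, any $m$ edges of $G_i$ meet its $K$ trees at most $m/\theta$ times on average.

## 7 Summaries of Light Clusters

### 7.1 Definitions

In a clean state, we declare every cluster with at most $2\bar q$ ports *light*. It ceases to be light as soon as it is split, is merged, or has more than $4\bar q$ ports. Other clusters are *heavy*. Clusters of different levels are different objects, even if they have the same vertices.

An *$i$-cell* is a light cluster of level $j<i$ that lies in no light cluster of level strictly between $j$ and $i$. The $i$-cells are disjoint.

The *summary* of a light $j$-cluster $C$ is a collection of *classes*. A class is an implicitly represented family of nonempty proper subsets of $C$, with one member designated as its *center*. Classes come in pairs of *partners*, whose members and centers are complements in $C$. The summary of a 0-cluster is empty. For $X,Y\subseteq C$ put
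$$\mathrm{dist}_j(X,Y)=p_j(X\triangle Y)+|\partial_jX-\partial_jY|.$$

A *part* of a light cluster is either one of its classes or the whole cluster. The whole cluster is its own only member and its own center.

An *$i$-tuple* consists of between 1 and $\beta$ parts, taken from distinct $i$-cells in one $i$-cluster $C$. Its *members* are the unions of one member from each part. Its *base* $B$ is the union of the centers, and we require $B\ne C$. The tuple is *$a$-linked* if its parts form a connected graph when we join two parts whose centers have at least $a$ edges of $G_i$ between them.

The *complement* of a tuple uses the partners of its classes, together with all vertices of $C$ outside its cells. Its members and its base are the complements in $C$ of those of the tuple.

**Algorithm 7.1 (Building the summary of a light $i$-cluster $C$).**

1. List all $i$-tuples in $C$ with $\partial_iB\le k+10\sigma$ and $p_i(B)\ge5\sigma$. These tuples and their complements are the *options*. Options with the same classes and the same remaining vertices are identified.
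2. Consider the complementary pairs of options in turn. If a base is within distance $\delta$ of an existing center, add that option to the corresponding class and the other option to its partner. Otherwise start two partner classes, with the two bases as centers.

The members of a class are those of its options. Complementary bases are at distance at least $p_i(C)\ge k$. So all centers are at pairwise distance above $\delta$ when they are chosen.

**Expiry.** Every insertion, deletion, or level change of an edge *touches* its two ends. When a cluster becomes or ceases to be light, each of its ports touches its vertex. A summary is discarded in three cases:

- its cluster has received $\gamma$ touches since the summary was built;
- its cluster ceases to be light;
- the summary of a lower-level cluster inside it is discarded.

By (1), a summary is also discarded whenever a lower-level cluster inside it becomes light. So its cells do not change while it exists. In each clean state we rebuild the missing summaries from the bottom up.

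**Records.** After rebuilding, we list for every $i$ all $\xi$-linked $i$-tuples that use a rebuilt cell and satisfy $\partial_iB\le k+10\sigma$ and $p_{i-1}(B)\ge5\sigma$. We store each of them once, as a *record* of level $i$. A record is discarded together with the summary of any of its cells.

### 7.2 Listing tuples

**Lemma 7.2.** *A summary has $\tilde O(1)$ classes.*

*Proof.* Group the centers by the value of $\partial_i$, in intervals of length $\delta/2$. Two centers of one group differ in more than $\delta/2$ ports. Each center has at most 256 outgoing edges in at least half of the trees. So one tree has this property for half of the group.

List the ports of $C$ in the preorder of that tree. Each such center is a union of intervals of this list, with at most 512 breakpoints. Round the breakpoints down to multiples of $\delta/2048$. The rounded positions, together with whether the center contains the root, determine the center. There are $O(\bar q/\delta)^{512}$ possibilities. ∎

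Membership in a center is tested in $\tilde O(1)$ time by descending through the summaries. We maintain the following data for each level $i$:

- the value $\partial_i$ of each center;
- the nonzero numbers of $G_i$-edges between centers in disjoint light clusters;
- for each light cluster and each tree of $G_i$, the ports of the cluster that lie in the tree.

Each vertex lies in $\tilde O(1)$ centers, and each edge lies in $\tilde O(1)$ trees. So a change costs $\tilde O(1)$ time. For a new summary, the data are computed by scanning $\tilde O(k)$ ports.

The next lemma is our counterpart of the LocalKCut procedure of [EHL26].

**Lemma 7.3.** *In a clean state, a given part lies in $\tilde O(1)$ $i$-tuples that are $\xi/2$-linked and have $\partial_iB\le2k$. They can be listed in $\tilde O(k)$ time.*

*Proof.* Fix such a tuple. At most 128 of its parts are classes, since each contributes at least $\theta$ to $\partial_iB$. By Markov's inequality, half of the trees $T$ have at most 512 edges leaving $B$ and at most $16\beta\bar q/\theta$ ports in the cells of the tuple. For such a tree, the edges of $T$ connect the parts into at most 512 groups.

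We recover the tuple by a search from the given part. Take an unprocessed port of $T$ at a known center, whose edge does not end in a cell already used. By default, add the whole cell at the other end. Alternatively, *guess* that the edge leaves $B$, or guess a class of that cell. When no port is left, either stop, or guess a new part joined to a known part by at least $\xi/2$ edges.

The correct search has $\tilde O(1)$ steps and makes $O(1)$ guesses, each with $\tilde O(1)$ choices. We run all searches within these bounds on all $K=\tilde O(k)$ trees, and test each outcome in $\tilde O(1)$ time. Each tree produces $\tilde O(1)$ tuples, and each desired tuple is produced by half of the trees. This also bounds their number. ∎

**Lemma 7.4.** *Algorithm 7.1 produces $\tilde O(1)$ options and takes $\tilde O(k)$ time.*

*Proof.* Split a tuple of Step 1 into its maximal $\xi$-linked subtuples, with bases $B_a$. At most $\sigma$ edges of $G_i$ join different bases, so $\sum_a\partial_iB_a\le k+12\sigma$. Each term is at least $\theta$, so there are at most 64 subtuples.

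Each subtuple has $p_i(B_a)\ge5\sigma$. This is the hypothesis if there is only one. Otherwise $\partial_iB_a\le k+12\sigma-\theta$, and (1) applies. Each subtuple thus has a part whose center holds at least $5\sigma/\beta$ ports of $C$. A scan of these ports finds the $\tilde O(1)$ such parts. Apply Lemma 7.3 to each of them, and try all combinations of at most 64 results. ∎

### 7.3 Correctness

**Lemma 7.5.** *In a clean state, every member of a class is within distance $\sigma$ of the center. Moreover, let $X$ be a member of an $i$-tuple with base $B$, where $\min(\partial_iX,\partial_iB)\le1.5k$. Then $|\partial_iX-\partial_iB|\le\sigma$, and $X\triangle B$ holds at most $\sigma$ ports of the cells.*

*Proof.* An edge of $G_i$ at a $j$-level cell either belongs to $G_j$ or gives a port of that cell. The $i$-ports are further ports of the cells. Hence, for a tuple or a complement,
$$\mathrm{dist}_i(X,B)\le\sum_{D}\mathrm{dist}(X\cap D,B\cap D).\tag{2}$$
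The sum is over the crossed cells $D$, and each distance is taken at the level of $D$.

We prove by induction that a member $X$ of a level-$i$ class with center $R$ satisfies $\mathrm{dist}_i(X,R)\le\epsilon_i\,\partial_iR$, where $\epsilon_i=4i\delta/\theta$. Let $B$ be the base of an option containing $X$. Fewer than $\gamma$ touches have occurred, so $\mathrm{dist}_i(B,R)\le2\delta$. The cuts of $B$ inside the cells are disjoint subsets of its cut in $G_i$. So (2) gives
$$\mathrm{dist}_i(X,R)\le\epsilon_{i-1}\partial_iB+2\delta\le\epsilon_{i-1}\partial_iR+4\delta\le\epsilon_i\,\partial_iR.$$
The first claim follows from $2k\epsilon_L\le\sigma$. In the second claim, the cuts of $B$ inside the cells have at most $2k$ edges in total. So the right side of (2) is at most $\sigma$. ∎

**Lemma 7.6 (Records).** *In a clean state, after rebuilding, each light cluster is used by $\tilde O(1)$ records. Every $2\xi$-linked $i$-tuple with $\partial_iB\le k+9\sigma$ and $p_{i-1}(B)\ge6\sigma$ is a record.*

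*Proof.* Fix a record, or a tuple as in the statement, and consider the period during which all of its summaries exist. In this period $\partial_iB$ and $p_{i-1}(B)$ change by at most $\beta\gamma\le\sigma$, and each link changes by less than $\gamma\le\xi/2$. So the parts stay $\xi/2$-linked, with $0<\partial_iB\le k+11\sigma$ and $p_{i-1}(B)\ge4\sigma$.

We claim that its cells are $i$-cells throughout the period. In a clean state, let $C'$ be a $j$-cluster, $j<i$, that lies above one of them, and let $Y=B\cap C'$. Suppose $p_j(Y)<4\sigma$. Then $\partial_jY>k-4\sigma$ by (1), and all of these edges leave $B$. So $\partial_i(B\setminus Y)<19\sigma<\theta$, which forces $B=Y$. This contradicts $p_{i-1}(B)\ge4\sigma$.

Thus $B$ holds at least $4\sigma$ ports of $C'$, and at least $3\sigma$ of them remain until the next clean state. If $C'$ became or ceased to be light, some cell of the tuple would receive $3\sigma/\beta\ge\gamma$ touches. This proves the claim.

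Every record is therefore among the tuples counted by Lemma 7.3. A tuple as in the statement met the conditions for a record when the last of its summaries was built, so it was stored then. ∎

**Lemma 7.7 (Covering).** *Consider a clean state in which all levels below $i$ are unbreakable. Let $A$ be a subset of an $i$-cluster $C$ with*
$$\partial_iA\le k+\sigma,\qquad 10\sigma\le p_{i-1}(A)\le\bar q,\qquad p_{i-1}(C\setminus A)\ge10\sigma.$$

1. *The set $A$ is a member of an $i$-tuple.*
2. *If $C$ is light and $p_i(A)\ge10\sigma$, then $A$ and $C\setminus A$ are members of classes of $C$.*

*Proof.* We use induction on $i$. Note that $A$ crosses at most 64 disjoint clusters.

We first bound the number of cells that $A$ meets. Start with the $(i-1)$-clusters in $C$, and descend into those that are heavy and meet $A$. We show that at every level $j$, the set $A$ has at most $\bar q$ $j$-ports in the clusters reached. This holds for $j=i-1$.

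Let $C'$ be a heavy $j$-cluster that is reached and meets $A$. It has more than $2\bar q$ ports, so $p_j(C'\setminus A)>q$. Hence $A$ crosses $C'$, and $j\ge1$. Unbreakability gives $p_{j-1}(A\cap C')\le q$. The next level therefore has at most $64q\le\bar q$ ports.

It follows that $A$ lies in the union of the $i$-cells and holds at most $L\bar q$ of their ports. Each cell contained in $A$ has at least $k$ ports. So $A$ meets at most $\beta$ cells.

Now let $D$ be a crossed cell of level $j$, and let $Y\in\{A\cap D,\,D\setminus A\}$. Suppose $p_j(Y)<10\sigma$. Then $\partial_jY>k-10\sigma$, and all of these edges leave $A$. So $\partial_i(A\triangle Y)<21\sigma<\theta$, and $Y$ equals $A$ or $C\setminus A$. This contradicts the hypotheses.

Both sides in $D$ thus have at least $10\sigma$ ports. By unbreakability, one of them has $p_{j-1}\le q$. Statement 2 at level $j$ places $A\cap D$ in a class. This proves Statement 1.

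For Statement 2, the cells of $C$ and their summaries have not changed since the summary of $C$ was built. By Lemma 7.5 and $\gamma\le\sigma$, the tuple met the conditions of Algorithm 7.1 at that time. ∎

## 8 The Evaluator Data Structure

An *evaluator* for a family of sets represents a function $X\mapsto\partial X+\sum_{v\in X}z(v)+c$ on its members and reports the minimum. It supports three *operations*: an edge update in its private version of $G$, a change of one $z(v)$ by $\pm1$, and a change of $c$. An edge with one end outside the underlying cluster acts as a change of $z$. Evaluators are persistent, by path copying, so they can be copied in constant time.

**Theorem 8.1.** *Every class and record has an evaluator with $\tilde O(1)$ time per operation. It is built in $\tilde O(k)$ time from the evaluators of the classes it uses. The edges leaving a minimizing member can be listed in $\tilde O(k)$ time.*

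### 8.1 Data structure description

**Lemma 8.2.** *Let a level-$j$ class have center $R$. If $\partial_jR\le0.49k$, then $R$ is its only member. If $\partial_jR\le0.53k$, then its members form a chain under inclusion.*

*Proof.* In the first case, Lemma 7.5 gives $\partial(X\triangle R)\le0.98k+\sigma<k$ for every member $X$. So $X=R$. In the second case, any two members satisfy
$$\partial(X\setminus Y)+\partial(Y\setminus X)\le\partial_jX+\partial_jY+p_j(X\triangle Y)<2k.$$
So one of the two differences is empty. ∎

When an option or record is built, call a class that it uses *flexible* if $\partial_jR>0.49k$. There are at most two flexible classes, and if there are two, both are chains. The members have the form $W\cup X_1\cup X_2$. Here $W$ is fixed, and $X_1,X_2$ range over the flexible classes, or are empty if these are absent. We have
$$\partial(W\cup X_1\cup X_2)=\partial W+\sum_{a=1,2}\big(\partial X_a-2w(X_a,W)\big)-2w(X_1,X_2).\tag{3}$$

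The $w$-terms count ports of the flexible cells. The value $\partial W$ is obtained from the stored values of the centers and a scan of $\tilde O(k)$ ports. So we copy the evaluators of the flexible classes and apply $\tilde O(k)$ operations to them. If there are two, we combine the copies in a *table*, described below. The evaluator of a class is the list of the evaluators of its options.

An operation is passed to every option. An option with one flexible class passes on at most one operation, and does so only if the cell contains a vertex of the operation. For example, an edge with one end $u$ in the cell contributes $[u\in X_1]$ or $1-[u\in X_1]$, according to whether its other end is outside or inside $W$.

The evaluator of a class with $\partial_jR\le0.53k$ contains no table at any depth. Indeed, the base of a table would extend to a member with $\partial_j\ge0.97k$. Such an evaluator accepts changes of $z(v)$ of any size.

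### 8.2 Operations

**Lemma 8.3.** *Apart from the work inside tables, an operation visits $\tilde O(1)$ nested evaluators.*

*Proof.* A visit corresponds to a path that descends through flexible classes of the at most $\Lambda$ light clusters containing a given vertex. These clusters have $\tilde O(1)$ classes and options in total. Call the number $\partial_jR$ the *value* of a class. All values on a path lie in $[0.48k,1.02k]$.

We claim that at most one path leads from a class $\mathcal K$ to a lower class $\mathcal K'$ if their values differ by at most $0.4k$. Extend the center of $\mathcal K'$ along a path, using the centers of all other parts. This gives a member $A$ of $\mathcal K$.

The set $A$ determines the path, from the bottom up. Distinct classes of a cell have distinct centers, so $A$ and the current class determine the next option. That option belongs to exactly one class.

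Two sets $A,A'$ obtained in this way share the edges that leave the center of $\mathcal K'$ inside its cluster. Lemma 7.5 therefore gives $\partial(A\triangle A')\le0.8k+4\sigma<k$. So $A=A'$, which proves the claim.

Split each path at its first step to a class of value below $0.7k$, if there is one. The claim applies to both pieces. A path is thus determined by its ends and at most one step. ∎

**Lemma 8.4.** *An operation on a table takes $\tilde O(1)$ time.*

*Proof.* Call the members of the two chains rows $X$ and columns $Y$. Each chain orders the vertices of its cell by when they first appear. Two vertices can be compared by giving them large opposite weights in a copy of the evaluator.

An edge $uv$ inside a cell, with $u$ earlier, contributes $[u\in X]-[v\in X]$. An edge between the two cells contributes $[u\in X]+[v\in Y]-2[u\in X][v\in Y]$. So it suffices to maintain
$$\min_{X,Y}\Big(a(X)+b(Y)-\big|\{(u,v)\in P:u\in X,\ v\in Y\}\big|\Big)\tag{4}$$
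under unit changes of vertex weights in $a$ and $b$, and under insertions and deletions of *points* in a multiset $P$. Initially $P$ is empty.

Call $I\subseteq P$ *independent* if each column $Y$ contains the second coordinates of at most $b(Y)-\min b$ points of $I$. The columns are nested, so this defines a matroid. The nullity of $P'\subseteq P$ is
$$\nu(P')=\max_Y\Big(\big|\{(u,v)\in P':v\in Y\}\big|-b(Y)+\min b\Big).$$
Indeed, at least this many points must be dropped, and dropping this many earliest points in the column order suffices.

Let $I$ be the greedy basis for the row order, with ties broken in a fixed way. For each $X$, the points with $u\in X$ form a prefix of that order. Hence (4) equals
$$\min b+\min_X\Big(a(X)-\big|\{(u,v)\in P\setminus I:u\in X\}\big|\Big).$$
We keep one chain evaluator for the last minimum, one for $b$, and one for $b(Y)-|\{(u,v)\in I:v\in Y\}|$. Trial operations on the third test whether an exchange preserves independence. We store $I$ and $P\setminus I$ in search trees sorted by column order. These trees can report the first and the last point of any range in row order.

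*Inserting a point $p$.* If $I+p$ is independent, it is the new greedy basis. Otherwise, the points whose removal restores independence form a prefix of $I+p$ in column order. Find this prefix by binary search, and remove its last point in row order.

*Deleting a point $p$.* If $p\notin I$, the basis is unchanged. Otherwise, the other points that can be added to $I-p$ form a suffix of $P\setminus I$ in column order. Add the first of them in row order, if there is one.

*Subtracting $[v\in Y]$ from $b$.* Insert a point $p=(\ast,v)$ that belongs to every row and comes first in row order. Then remove $p$ from $P$ and change $b$. By the formula for $\nu$, this contracts $p$ in the matroid. So the new greedy basis is $I-p$.

*Adding $[v\in Y]$ to $b$.* Change $b$ and add $p=(\ast,v)$ at the same time. Contracting $p$ gives back the old matroid. So the greedy basis is $I+p$ if $\{p\}$ is independent, and $I$ otherwise. Now delete $p$.

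Changes to $a$ are applied directly. Each case uses $\tilde O(1)$ operations on chain evaluators. These contain no tables, so Lemma 8.3 bounds their cost. ∎

To find a minimizing member, descend through minimizing options. In a table, first find a best row. Then subtract its $\tilde O(k)$ points from a copy of $b$ to find a best column. The member crosses $O(L)$ light clusters on this descent. Its outgoing edges are found by scanning the ports of the clusters and cells involved. The same scan lists the edges leaving a base. This proves Theorem 8.1.

## 9 The Dynamic Algorithm

We run Theorem 5.1 on every $Q_i$. A record of level $i$ is *large* if $q/100\le p_{i-1}(B)\le1.5\bar q$ when it is created. Large records enter a queue, and are *tested* in clean states as follows. Let $C$ be the $i$-cluster containing $B$.

- If $p_{i-1}(C\setminus B)\ge q/200=2\psi k$, then the boundary of $B$ in $G_i$ is a sparse cut. The record stays in the queue.
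- Otherwise $p_{i-1}(C)\le2\bar q$, so $C$ is light. The record *waits* at $C$, and returns to the queue when the summary of $C$ is discarded.

**Algorithm 9.1.** Initially all edges have level $L$. An edge update is passed to all the structures above. In particular, it is passed to the evaluators of the classes whose cluster contains one of its ends, and of the records with a cell containing one of its ends. At initialization and after every update, do the following.

1. While the packing of some $G_i$ returns a weak cut, process it with Algorithm 6.2.
2. Declare new light clusters. Rebuild the missing summaries, and create the new records and evaluators.
3. Call the instances of Theorem 5.1 and test the queued records. As soon as a sparse cut is found, process it and return to Step 1.
4. Take the smallest minimum of all class and record evaluators, which we keep in a heap. Output it if it is at most $k+\sigma$. Otherwise report that $\lambda$ is larger.

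### 9.1 Correctness

**Lemma 9.2.** *In Step 4 every level is unbreakable.*

*Proof.* Let $i$ be the lowest level that is not. Take a cut of an $i$-cluster $C$ with at most $k+\sigma$ edges and with $p_{i-1}>q$ on both sides.

The cut crosses at most 64 $(i-1)$-clusters. In each of them, one side has at most $q$ ports, and we move that side across. This gives a bipartition of a component of $Q_i$, possibly trivial, with at most $66q$ crossing edges. By Theorem 5.1, one side $A$ of the original cut has $p_{i-1}(A)\le q_0+64q=\bar q$.

By Lemma 7.7, $A$ is a member of an $i$-tuple. Split the tuple into its maximal $2\xi$-linked subtuples, with bases $B_a$. At most $\sigma$ edges of $G_i$ join different bases. By Lemma 7.5, $\sum_a\partial_iB_a\le k+4\sigma$, so there are at most 64 subtuples. One of them satisfies
$$q/70\le p_{i-1}(B_a)\le\bar q+\sigma,\qquad p_{i-1}(C\setminus B_a)\ge q-\sigma.$$
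By Lemma 7.6 it is a record, and it is large. The queue is empty, so it is waiting. Then $p_{i-1}(C\setminus B_a)<q/200+\gamma$, a contradiction. ∎

**Lemma 9.3.** *If $\lambda\le k+\sigma$, then in Step 4 a side of a minimum cut is a member of a class or of a record.*

*Proof.* Fix a minimum cut. Let $i$ be minimal such that one of its sides $A$ is a proper subset of an $i$-cluster $C$ and has $p_i(A)<10\sigma$. The level $L$ qualifies, and $i\ge1$.

We claim that $A$ and $C\setminus A$ both have $p_{i-1}\ge10\sigma$. Suppose that one of them, $Y$, does not. If $Y=C\setminus A$, then $p_i(C)<k$, so $C=V$. In either case $Y$ is a side of the minimum cut. By (1), every nonempty intersection of $Y$ with an $(i-1)$-cluster has $\partial_{i-1}>k-10\sigma$. So there is only one such intersection, and it is a proper subset of its cluster. This contradicts the minimality of $i$.

By Lemma 9.2, one of $A$ and $C\setminus A$ has $p_{i-1}\le q$. If $C=V$, we may assume that it is $A$.

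*Case 1: $p_{i-1}(A)\le q$.* By Lemma 7.7, $A$ is a member of an $i$-tuple. Any partition of $A$ into two nonempty sets has at least $(2k-\lambda)/2$ crossing edges. All but $10\sigma$ of these lie in $G_i$. By Lemma 7.5, every bipartition of the parts has at least $k/3$ edges of $G_i$ between its centers. So the tuple is $2\xi$-linked, and Lemmas 7.5 and 7.6 show that it is a record.

*Case 2: $C\ne V$ and $p_{i-1}(C\setminus A)\le q$.* Then $C$ has at most $q+10\sigma$ ports and is light. Also $p_i(C\setminus A)\ge k-10\sigma$. Lemma 7.7(2), applied to $C\setminus A$, places $A$ in a class. ∎

Every evaluator in the heap reports the exact size of some cut of $G$. With Lemma 9.3, this shows that Step 4 is correct.

### 9.2 Running time analysis

The initial graph has at least $nk/2$ edges, so $n=O(U/k)$. By Lemma 6.3 and Theorems 4.1 and 5.1, the hierarchy, the packings, and the certificates take $\tilde O(U)$ time.

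A cluster becomes or ceases to be light only at initialization, after a split or merge, or after its number of ports has crossed the gap between $2\bar q$ and $4\bar q$. There are $\tilde O(U/k)$ such events, and each causes $\tilde O(k)$ touches. So there are $\tilde O(U)$ touches in total.

A touch counts towards at most $\Lambda$ summaries, and an expiry discards at most $\Lambda$ further summaries. Hence $\tilde O(U/\gamma)=\tilde O(U/k)$ summaries are built. Each of them, with its records and evaluators, takes $\tilde O(k)$ time by Lemmas 7.3 and 7.4 and Theorem 8.1.

A test takes $\tilde O(k)$ time. We charge it to the creation of the record, to a processed cut, or to the discarded summary at which the record waited. In the last case the cluster had $p_{i-1}(C)\le2\bar q$. It then consists of $\tilde O(1)$ light $(i-1)$-clusters, so only $\tilde O(1)$ records waited there.

Finally, an edge update reaches $\tilde O(1)$ evaluators by Lemmas 7.2 and 7.6, and takes $\tilde O(1)$ time in each. Theorem 8.1 lists the stored cut. This proves Theorem 1.3, and with it Theorem 1.1. ∎
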